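\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hE}{\widehat{\mathcal E}}

\title{Control at a distance of rigid bodies in a two-dimensional\\ viscous incompressible fluid by a single scalar input}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
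\maketitle

\begin{abstract}
We study rigid bodies moving in a two-dimensional Navier--Stokes fluid, in the whole plane or in a bounded container, with no-slip or Navier boundary conditions. We show that one scalar input controls the system. The force is $a(t)f(x)$, where $f$ is an explicit smooth field, the sum of three circular vortices, supported in an arbitrarily small disk away from the bodies. In any given time, and from any state of finite energy, the bodies reach prescribed positions and velocities exactly. On the way they stay close to a prescribed path, and the fluid ends close to a prescribed velocity field. The only exception is a frictionless disk with its center of mass at its center, whose spin is conserved. The proof uses exact Euler flows in which small vortices are carried by the core of a larger one, and a transport construction confined to a disk.
\end{abstract}

\noindent\textbf{Keywords:} fluid-solid interaction; Navier--Stokes equations; scalar input; impulsive control; return method; no-slip condition.

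\tableofcontents

\section{Introduction}

We begin with the equations, then state the theorem and compare it with earlier work.

\subsection{The mathematical model}

Let $\Omega$ be $\R^2$ or a smooth bounded connected open subset of $\R^2$. It contains $N\geq0$ solids, which are smooth, compact and simply connected. The $i$-th solid has mass $m_i>0$, moment of inertia $\mathcal J_i>0$, center of mass $h_i$ and angle $\vartheta_i$. With $q=(h_i,\vartheta_i)_i\in\R^{3N}$, it occupies $\cS_i(q)=h_i+R(\vartheta_i)\cS_{i,0}$, where $R(\vartheta)$ is the rotation by $\vartheta$. Let $\cQ$ be the open set of $q$ for which the solids are disjoint and contained in $\Omega$. The fluid fills the connected set $\cF(q)=\Omega\setminus\bigcup_i\cS_i(q)$.

For a force $\xi$ supported in the fluid, the equations are
\begin{equation}\label{sys}
\begin{gathered}
\partial_tu+u\cdot\nabla u+\nabla\pi-\Delta u=\xi,\qquad \div u=0\qquad\text{in }\cF(q(t)),\\
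(u-u_S)\cdot n=0,\qquad (D(u)n)_{\rm tan}=-\mu(u-u_S)_{\rm tan}\qquad\text{on }\partial\cF(q(t)),\\
m_ih_i''=-\int_{\partial\cS_i}(2D(u)-\pi\,{\rm Id})n,\qquad
\mathcal J_i\vartheta_i''=-\int_{\partial\cS_i}(x-h_i)^\perp\cdot(2D(u)-\pi\,{\rm Id})n .
\end{gathered}
\end{equation}
Here $D(u)$ is the symmetric gradient, $n$ points out of the fluid, and $x^\perp=(-x_2,x_1)$. We have set $u_S=h_i'+\vartheta_i'(x-h_i)^\perp$ on $\cS_i$ and $u_S=0$ on $\partial\Omega$. The friction coefficient $\mu$ lies in $[0,\infty]$, and $\mu=\infty$ means the no-slip condition $u=u_S$. We extend $u$ by $u_S$ in the solids.

\subsection{Definition of solutions}

Let $\cH(q)$ be the space of divergence-free $u\in L^2(\Omega)$ which are tangent to $\partial\Omega$ and equal to a rigid field $l_i+r_i(x-h_i)^\perp$ in each solid. We put
\[
\Pi u=(l_i(u),r_i(u))_i,\qquad (u,v)_q=\int_{\cF(q)}u\cdot v+\sum_i\big(m_i\,l_i(u)\cdot l_i(v)+\mathcal J_i\,r_i(u)r_i(v)\big).
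\]
The dense subspace $\cV(q)$ consists of the fields which are $H^1$ in $\cF(q)$ and, when $\mu=\infty$, satisfy the no-slip condition. A \emph{state} is a pair $(q,u)$ with $u\in\cH(q)$. Distances between states are measured in $\R^{3N}\times L^2(\Omega)$.

\begin{definition}\label{defsol}
A pair $(q,u)$ is a strong solution if $q$ is $H^2$ in time, if $u,\nabla u,\nabla^2u,\partial_tu$ are square integrable over the space-time fluid domain, and if \eqref{sys} holds almost everywhere for some pressure. A solution on $[0,T]$ is a continuous curve of states with $\int_0^T\|u\|^2_{\cV(q(t))}dt<\infty$ which is a strong solution on $[t_0,T]$ for every $t_0>0$.
\end{definition}

In the setting of \cite{K}, integration by parts shows that such a solution is a weak solution in the sense used there.

\subsection{Main result}

Fix a smooth function $\varpi$ which equals $1$ on $[0,\frac12]$, is positive on $[0,1)$, and vanishes on $[1,\infty)$. The circular vortex of center $c$ and radius $r$ is
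\[
\phi_{c,r}(x)=\varpi(|x-c|/r)\,(x-c)^\perp .
\]
Given a control disk $U=B(x_c,5\ell)$, we use the profile
\begin{equation}\label{prof}
f(x)=f_*\Big(\frac{x-x_c}{\ell}\Big),\qquad f_*=\phi_{(0,0),\,4}+\phi_{(1,0),\,1/10}+\phi_{(0,1),\,1/1000}.
\end{equation}
It is divergence-free and belongs to $C_c^\infty(U)$. For a disk $B$ we write $\cQ_B=\{q\in\cQ:\overline B\subset\cF(q)\}$. Our only assumption on the solids is
\begin{equation}\label{hyp}
\text{if $\mu=0$, then no solid is a disk centered at its center of mass.}
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{hyp}. Let $T>0$, $\eps>0$, $\Gamma\in C([0,T];\cQ_U)$, $u_0\in\cH(\Gamma(0))$ and $u_f\in\cH(\Gamma(T))$. There exist $a\in C_c^\infty((0,T);\R)$ and a solution $(q,u)$ of \eqref{sys} with
\[
\xi(t,x)=a(t)f(x),\qquad (q,u)(0)=(\Gamma(0),u_0),
\]
such that $q(t)\in\cQ_U$ for all $t$ and
\[
q(T)=\Gamma(T),\qquad q'(T)=\Pi u_f,\qquad \max_{[0,T]}|q-\Gamma|<\eps,\qquad \|u(T)-u_f\|_{L^2(\Omega)}<\eps .
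\]
\end{theorem}

The number of inputs is minimal, and \eqref{hyp} is necessary. Indeed, when $\mu=0$ the stress on a circle is normal to it, so a disk centered at its center of mass has constant angular velocity whatever the force $\xi$.

Theorem \ref{main} contains the main theorem of Kolumb\'an \cite{K}. That theorem gives the exact final position and velocity when $\Omega=\R^2$, $N=1$, $\mu<\infty$, the solid is not a disk, $u_0\in H^4$, $\curl u_0\in L^1$ and $T$ is small. Its control ranges over all of $L^2((0,T)\times\Omega_c)$, and the interior of $\Omega_c$ is assumed to contain a point $x_c$ outside the initial and final solids. The positions avoiding $x_c$ form a path-connected set, homeomorphic to $(\R^2\setminus\cS_{1,0})\times\R$. It therefore suffices to choose $\Gamma$ in that set, and then $\ell$ small.

\medskip\noindent\textbf{References.}
For a perfect fluid, Glass, Kolumb\'an and Sueur proved exact controllability of one solid \cite{GKS} and exact tracking for several solids \cite{GKS2}. Tracking at low Reynolds number is studied in \cite{K2}. For the Navier--Stokes equations coupled with a solid, the results of \cite{BG,BO,D,IT} give null controllability for small data.

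For the fluid alone with no-slip walls, J.-L. Lions' global controllability problem was recently solved by Huang, Liu and Zhuo \cite{HLZ} and by Liao, L\"u, Wang and Zhang \cite{LLWZ}. In those papers a ``scalar control'' is one component of the force, which is still an arbitrary function of $(t,x)$. Control by finitely many functions of time goes back to Agrachev and Sarychev \cite{AS}. Nersesyan and Rissel \cite{NR} used a localized force driven by four such functions on the torus; see also \cite{FD} on finite-dimensional localized forces. For $N=0$, Theorem \ref{main} gives global approximate controllability with no-slip walls by one function of time.

We borrow several ideas. Fast Euler flows which start and end at rest come from Coron's return method \cite{C}. Creating forces by oscillations is the convexification argument of \cite{AS}, and our way of iterating it with parameters is close to \cite{GHM}. Exactness is obtained by a topological argument, as in \cite{GKS,K}. The principle of Section \ref{enl} is found in \cite{HLZ}: fluid is carried through the control zone by brackets of potential flows, with a feedback term in the force. Our version of it is confined to a disk, so it needs no boundary layers and is compatible with free solids. The main new ingredient is the use of the three vortices in Section \ref{three}.

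\medskip\noindent\textbf{Generalizations and open problems.}
We do not treat dimension three, where we know no substitute for a compactly supported vortex with a rigid core. The path $\Gamma$ is followed in the uniform norm only, and not in the $C^2$ norm considered in the open problems of \cite{K}. The proof gives no useful bound on the size of $a$.

\paragraph{Plan of the paper.}
Section \ref{prel} reduces Theorem \ref{main} to two statements about forces supported in a disk. They are proved in Sections \ref{three} and \ref{enl}. Section \ref{end} records two consequences. Appendix \ref{app} constructs the flow used in Section \ref{enl}.

\section{Preliminary reductions}\label{prel}

Translations and the Navier--Stokes scaling preserve our class of systems, so we take $U=B_5$ and $f=f_*$, where $B_r=B(0,r)$. Gradients of functions compactly supported in the fluid are absorbed in the pressure without comment.

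\subsection{A reduction to a fixed domain}

Fix $q^*\in\cQ$ and $\delta>0$. For $q$ near $q^*$, move the solids along the segment from $q^*$ to $q$, cut off the stream functions of their velocities, and take the time-one flow. This gives an area-preserving diffeomorphism $X=X_{q^*,q}$, smooth in $q$, with $X_{q^*,q^*}={\rm id}$. It is the rigid displacement near each solid and the identity at distance $\geq\delta$ from the solids. The construction is continuous in $q^*$ and uniform on compact sets. We call it a \emph{chart}, and always take it equal to the identity near $\partial\Omega$ and near the supports of the forces.

The push-forward $v^q=X_*v=(DX\,v)\circ X^{-1}$ maps $\cH=\cH(q^*)$ onto $\cH(q)$ and $\cV=\cV(q^*)$ onto $\cV(q)$. With $u=v^q$, system \eqref{sys} becomes
\begin{equation}\label{chart}
\mathsf m_q(v',\psi)+\mathsf a_q(v,\psi)+\mathsf b_q(v,v,\psi)=\int\xi\cdot\psi\quad(\psi\in\cV),\qquad q'=\Pi v^q .
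\end{equation}
Here $\mathsf m_q(v,\psi)=(v^q,\psi^q)_q$ and, with $\Xi_v=(\partial_qX\,\Pi v^q)\circ X^{-1}$,
\begin{align*}
\mathsf a_q(v,\psi)&=2\int_{\cF(q)}D(v^q):D(\psi^q)+2\mu\int_{\partial\cF(q)}(v^q-v^q_S)\cdot(\psi^q-\psi^q_S),\\
\mathsf b_q(v,w,\psi)&=\int_{\cF(q)}\big((v^q-\Xi_v)\cdot\nabla w^q+w^q\cdot\nabla\Xi_v\big)\cdot\psi^q+\sum_im_i\,r_i(v)\,l_i(w)^\perp\cdot l_i(\psi).
\end{align*}
The boundary term is omitted if $\mu=\infty$. Write $|\cdot|$ for the norm of $\cH$, and $\|v\|_*=|v|^{1/2}\|v\|_\cV^{1/2}$. By Korn's inequality, $\mathsf m_q+\mathsf a_q$ is coercive on $\cV$. The field $v^q-\Xi_v$ is divergence-free and tangent to $\partial\cF(q)$. Integration by parts and Ladyzhenskaya's inequality therefore give
\begin{equation}\label{tri}
|\mathsf b_q(v,w,w)|\leq C|v||w|^2,\qquad
|\mathsf b_q(v,w,\psi)|\leq C\|v\|_*\min\big(\|w\|_\cV\|\psi\|_*,\ \|w\|_*\|\psi\|_\cV\big).
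\end{equation}
The derivatives of the three forms in $q$ obey the same bounds as the forms themselves.

We shall need the following form of the usual Cauchy theory; compare \cite{CT}.

\begin{proposition}\label{cauchy}
Let $q_0\in\cQ_B$, $u_0\in\cV(q_0)$ and $\xi=\xi_0+\mathcal K(t)(u|_B)$, with $\xi_0\in L^2((0,T)\times B)$ and $\mathcal K\in C([0,T];\mathcal L(L^2(B)))$. There is a unique strong solution. It continues, with bounds depending on the norms of the data, as long as $q$ stays in a compact subset of $\cQ_B$. If $u_0\in\cH(q_0)$ and $\xi=0$, there is a solution for a short time.
\end{proposition}

\begin{proof}
Take $q^*=q_0$ and let $A$ be the self-adjoint operator defined by $\mathsf a_{q^*}$. Its domain embeds in $H^2(\cF)$ by Stokes regularity (see \cite{BdV} for Navier conditions). Since the chart is rigid near the boundary, $\mathsf a_q-\mathsf a_{q^*}$ can be integrated by parts without boundary terms. Thus \eqref{chart} reads $v'+Av=F$, with
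\[
|F|\leq C|q-q^*|\big(|v'|+\|v\|_{D(A)}\big)+C\|v\|_*\|v\|_\cV^{1/2}\|v\|_{D(A)}^{1/2}+C\|\xi\|_{L^2},
\]
and with the corresponding bound for differences. Maximal $L^2$ regularity gives a contraction in $H^1(\cH)\cap L^2(D(A))$ for a short time.

The energy equality bounds $v$ in $L^\infty(\cH)\cap L^2(\cV)$. Put $Y=\mathsf m_q(v,v)+\mathsf a_q(v,v)$. Testing with $v'$ and using the bound above, we get
\[
Y'+c\big(|v'|^2+\|v\|^2_{D(A)}\big)\leq C(1+Y)Y+C\|\xi\|_{L^2}^2 .
\]
Since $\int Y$ is bounded, Gronwall's lemma gives continuation from chart to chart.

For $\xi=0$, the same inequality multiplied by $t$ bounds the strong norms on $\{t\geq t_0\}$ in terms of $t_0$ and $|u_0|$. Approximating $u_0\in\cH$ by elements of $\cV$, we pass to the limit by local compactness. The limit is weakly continuous at $t=0$, and hence continuous there by the energy inequality.
\end{proof}

\subsection{Stability and fast motions}

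All constructions will depend on a parameter $p$ in a compact metric space $P$. A \emph{family of states} is a continuous map $p\mapsto(q_p,u_p)$ with $\|u_p\|_{\cV(q_p)}$ bounded. A \emph{family of trajectories} consists of strong solutions on a common interval, issued from a family of states, with positions in a compact subset of $\cQ$. Their forces must be continuous in $p$ with values in $L^2_{t,x}$. They must also be supported in a disk $B+x_p$, with $x_p$ continuous, which stays in the fluid at a distance from $\partial\cF$ bounded below. We allow finite concatenations of such families, and usually omit $p$ and $x_p$ from the notation.

The following identity will be used repeatedly. Let $y$ be divergence-free and compactly supported in $B$. If $u$, $u+y$ and $\tilde u$ solve \eqref{sys} with forces $\xi$, $\bar\xi$ and $\tilde\xi$, then
\begin{equation}\label{sub}
v=\tilde u-y\ \text{ solves \eqref{sys} with force }\ \xi+(\tilde\xi-\bar\xi)-y\cdot\nabla e-e\cdot\nabla y,\qquad e=v-u\text{ in }B .
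\end{equation}

\begin{lemma}\label{stab}
Let $(q,u)$ be a family of trajectories with force $\xi$. Let $(\tilde q,v)$ be a strong solution with force $\xi+G$, where $G$ is supported in $\overline B$. Set $e=v-(X_{q,\tilde q})_*u$, so that $e=v-u$ in $B$, and
\[
E(t)^2=\sup_{[0,t]}\big(|\tilde q-q|^2+\|e\|^2_{L^2(\Omega)}\big)+\int_0^t\|\nabla e\|^2_{L^2(\cF(\tilde q))}.
\]
\begin{itemize}
\item[(i)] There are $c,C>0$, depending only on the family, such that as long as $E(t)\leq c$,
\[
E(t)^2\leq CE(0)^2+C\sup_{s\leq t}\Big|\int_0^s\!\!\int_BG\cdot e\Big| .
\]
\item[(ii)] Consider a sequence of such solutions, with arbitrary parameters $p_n$, such that $E_n(0)\to0$ and $G_n=h_n-y_n\cdot\nabla e_n-e_n\cdot\nabla y_n$. Suppose that $h_n\rightharpoonup0$ in $L^2_{t,x}$, and that the $y_n$ are divergence-free, supported in $B$ and bounded in $L^\infty_tW^{1,\infty}_x$. Then $E_n(T)\to0$.
\end{itemize}
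\end{lemma}

\begin{proof}
(i) Divide $[0,T]$ into a bounded number of intervals on each of which one chart can be used. The maps $X_{q,\tilde q}$ and $X_{q^*,\tilde q}\circ X_{q^*,q}^{-1}$ agree near the boundary and differ by $O(|\tilde q-q|)$ in every $C^m$. Since $u$ is bounded in $L^\infty H^1\cap L^2H^2$, we may replace $e$ by the difference of the two solutions in the chart.

Keep the letters $u,v,e$ in the chart. Subtract the two equations \eqref{chart} and test with $e$. The convective terms give
\[
\mathsf b_{\tilde q}(v,e,e)+\mathsf b_{\tilde q}(e,u,e)+(\mathsf b_{\tilde q}-\mathsf b_q)(u,u,e).
\]
By \eqref{tri}, the quantity $Y=\mathsf m_{\tilde q}(e,e)+|\tilde q-q|^2$ satisfies
\[
Y'+c\|e\|_\cV^2\leq C\big(1+|u'|+\|u\|_\cV^2\big)Y+2\int_BG\cdot e .
\]
We integrate and apply Gronwall's lemma.

(ii) Stop at the first time $T_n\leq T$ at which $E_n=c$, if there is one. The terms containing $y_n$ contribute at most $C\int E_n^2$ in (i). By Gronwall's lemma, it suffices to show that $\mathbf 1_{[0,T_n]}e_n$ is relatively compact in $L^2((0,T)\times B)$.

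In each chart, $v_n$ is bounded in $L^\infty(\cH)\cap L^2(\cV)$. By \eqref{chart} and \eqref{tri}, the functions $\mathsf m_{\tilde q_n}(v_n,\psi)$ are equicontinuous for $\psi\in\cV$, and by density for $\psi\in\cH$. The $\tilde q_n$ are uniformly Lipschitz. So a subsequence of $v_n$ converges weakly in $\cH$, uniformly in time. Rellich's theorem and the bound in $L^2(\cV)$ then give strong convergence in $L^2_tL^2(B)$. The same argument applies to $u_{p_n}$. Hence $E_n(T_n)\to0$, and no stopping occurs for large $n$.
\end{proof}

In particular, solutions depend continuously on the initial state and on the force. The states of a family of trajectories at a given time therefore form a family of states.

For $g$ supported in the fluid, define $\mathbb Pg\in\cH(q)$ by $(\mathbb Pg,\psi)_q=\int g\cdot\psi$. Let $W(s,x)$ and $g(s,x)$ be smooth for $0\leq s\leq S$ and compactly supported in $\cF(q)$, with $\div W=0$. With $q$ frozen, consider
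\begin{equation}\label{lin}
\partial_sv^*=\mathbb P\big(g-W\cdot\nabla v^*-v^*\cdot\nabla W\big).
\end{equation}
If $\Phi_s$ is the flow of $W$, the substitution $v^*=\Phi_{s*}y$ turns \eqref{lin} into
\[
y'=(\Phi_{s*})^{-1}\,\mathbb P\big(g-2(\Phi_{s*}y)\cdot\nabla W\big).
\]
This is a linear differential equation in $\cH(q)$ with bounded, strongly continuous coefficients. We understand \eqref{lin} in this sense. It is uniquely solvable forward and backward in $s$.

\begin{lemma}\label{fast}
Let $(q^\tau,v^\tau)$ be strong solutions on $[0,\tau S]$ with force $\tau^{-1}(g-W\cdot\nabla v^\tau-v^\tau\cdot\nabla W)$, where $g$ and $W$ are evaluated at $s=t/\tau$. If the initial states tend to $(q,v^*(0))$ as $\tau\to0$, then $(q^\tau,v^\tau)(\tau s)\to(q,v^*(s))$ uniformly in $s$. The convergence is uniform in $p$ if the data are continuous in $p$ and the initial states converge uniformly.
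\end{lemma}

\begin{proof}
The energy equality bounds $v^\tau$ in $L^2$, so $q^\tau\to q$ uniformly. Work in the chart centered at $q$. Approximate $y$ within $\delta$ in $C^1([0,S];\cH)$ by $y_\delta\in C^1([0,S];\cV)$. Then $v_\delta=\Phi_{s*}y_\delta$ belongs to $C^1(\cH)\cap C(\cV)$ and solves \eqref{lin} up to $O(\delta)$ in $\cH$. Test \eqref{chart} with $e=v^\tau-v_\delta(t/\tau)$ and absorb the terms in $\|e\|_\cV$ by means of \eqref{tri}. This gives
\[
\frac d{dt}\mathsf m_{q^\tau}(e,e)\leq\frac C\tau\big(|e|^2+\delta^2+C_\delta|q^\tau-q|^2\big)+C_\delta .
\]
Apply Gronwall's lemma, let $\tau\to0$, and then let $\delta\to0$. Along a sequence $p_n\to p$, comparison with the same $v_\delta$ only adds $o(1)$ inside the parenthesis. This proves uniformity.
\end{proof}

\subsection{Replacing one class of controls by another}

A family of trajectories is \emph{approximable} by a class of forces if, for every $\eps>0$, there is a family with forces in that class and the same initial states, whose positions at all times and whose final states are $\eps$-close to the original ones, for all $p$.

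Approximability is transitive. It can also be checked separately on finitely many consecutive time intervals. To see this, replace the last piece first; by Lemma \ref{stab} its new control still works from nearby states; then proceed backward.

\begin{definition}
Fix a disk $B$ and closed subspaces $\cE,\cE'$ of $L^2(B;\R^2)$. We write $\cE'\prec\cE$ in $B$ if every family of trajectories with disk $B+x_p$ and forces valued in $\cE'$ is approximable by forces valued in $\cE$, both spaces being translated by $x_p$. We set $\hE=\{g:\R g\prec\cE\}$.
\end{definition}

Let $K\in C_c^\infty(B)$ be divergence-free. A \emph{jump along $K$} replaces $u$ by $u+\lambda_pK$, with $\lambda_p$ continuous, at a time independent of $p$.

\begin{lemma}\label{sat}
\begin{itemize}
\item[(i)] $\hE$ is a closed subspace containing $\cE$, and $\hE\prec\cE$.
\item[(ii)] An unforced family with finitely many jumps along fields of $\hE$, occurring before the final time, is approximable by forces in $\cE$.
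\item[(iii)] Let $K\in C_c^\infty(B)$ be divergence-free, and suppose the following. For every unforced family $(q,u)$ on an interval $[-t_0,t_0]$, every continuous $\lambda_p$ and every $\eps>0$, forces in $\cE$ can drive $(q,u)(0)$ to within $\eps$ of $(q(0),u(0)+\lambda_pK)$, in a time less than $\eps$ and with displacements less than $\eps$. Then $K\in\hE$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A force valued in the closed span of $\hE$ is approximated in $L^2$, uniformly in $p$, by sums $\sum_{i=1}^I\alpha_i(p,t)g_i$ with $g_i\in\hE$ and $\alpha_i$ continuous. Multiply $\alpha_i$ by $I\mathbf 1_{[(i-1)/I,\,i/I)}(nt\bmod1)$. The resulting forces converge weakly to that sum and use one $g_i$ at a time. Lemma \ref{stab}(ii) shows that the closed span is $\prec\cE$, so it equals $\hE$.

(ii) Replace each jump by the force $\tau^{-1}\lambda_pK$ during a time $\tau$, and apply Lemma \ref{fast} with $W=0$.

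(iii) Consider a family with force $\alpha_p(t)K$. Let $\beta=\int_0^t\alpha_p$, and let $\beta_n$ be the step function obtained by sampling $\beta$ at the times $jT/n$, $0\leq j<n$. Let $\tilde u$ be the unforced solution having the jumps of $\beta_nK$, and put $y=(\beta_n-\beta)K$. Then $\tilde u-y$ has no jumps. By \eqref{sub} and Lemma \ref{stab}(ii), it converges to the given family. Now use the hypothesis to replace the jumps, starting from the last one.
\end{proof}

A force is \emph{balanced} if $\int g=0$ and $\int g\cdot x^\perp=0$. For a disk $O$, let $\cB(O)$ be the space of balanced fields in $L^2(O)$. It is the closure of the set of fields $\div\Sigma$, with $\Sigma\in C_c^\infty(O)$ a symmetric tensor, because both have the rigid fields as orthogonal complement. Here are the two local results on which the proof rests.

\begin{theorem}\label{thmA}
Let $c_*=(-1,1)/\sqrt2$. Then $\cB(B(c_*,\frac1{30}))\prec\R f$ in $U$.
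\end{theorem}

\begin{theorem}\label{thmB}
There are absolute constants $c_1,C_1>0$ such that $\cB(B_{(1+c_1)r})\prec\cB(B_r)$ in $B_{C_1r}$, for all $r>0$.
\end{theorem}

\subsection{Proving Theorem \ref{main} by means of fast changes of velocity}

We will deduce from Theorems \ref{thmA} and \ref{thmB} that the whole velocity field can be reset almost instantly.

\begin{theorem}\label{reset}
Assume \eqref{hyp}. Let $(q_p,u_p)$ be a family of states whose positions lie in $\cQ_U$ and in the domain of one chart. Let $u_p^1\in\cH(q_p)$ be continuous in $p$. For every $\eps>0$ there are $\tau<\eps$ and a family of trajectories on $[0,\tau]$, issued from $(q_p,u_p)$, with forces $a_p(t)f$, such that
\[
\max_{[0,\tau]}|q_p(t)-q_p|<\eps,\qquad\|u_p(\tau)-u_p^1\|_{L^2}<\eps .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{reset}]
Cutting off the stream functions of rigid fields gives linear maps $\mathcal L(q):\R^{3N}\to\cV(q)$, continuous in $q$ near $\Gamma$, with $\Pi\mathcal L(q)={\rm Id}$. By approximation we may assume that $\Gamma$ is smooth and $u_f\in\cV(\Gamma(T))$, without changing $\Gamma(0)$, $\Gamma(T)$ or $\Pi u_f$.

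Let $P$ be the closed ball of small radius $\kappa$ in $\R^{3N}\times\R^{3N}$. For $p=(p_1,p_2)$ put $\Gamma_p(t)=\Gamma(t)+tp_1/T$. Let $\theta=T/n$. We take $a=0$ on $[0,\theta]$, after which the velocity belongs to $\cV$. At each time $j\theta$, $1\leq j\leq n-2$, we apply Theorem \ref{reset} with target $\mathcal L(q)\Gamma_p'(j\theta)$, where $q$ is the current position. At time $T-\theta$ we apply it with target
\[
w+\mathcal L(q)(\Pi u_f+p_2-\Pi w),\qquad w=(X_{\Gamma(T),q})_*u_f .
\]
Each application is made with accuracy $\theta^2$, and $a=0$ the rest of the time.

As long as $|q-\Gamma|\leq2\kappa$, the chart hypothesis holds, and all the targets belong to a family of states independent of $n$. By Lemma \ref{stab}, the state varies by $o(1)$ during each unforced phase following a reset, uniformly as $n\to\infty$. Each intermediate step therefore displaces the solids by $\theta\Gamma_p'(j\theta)+o(\theta)$. The first and last steps displace them by $O(\theta)$. By induction the construction continues up to time $T$, and uniformly in $p$,
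\[
\max_{[0,T]}|q_p-\Gamma_p|=o(1),\qquad F(p):=\big(q_p(T)-\Gamma(T),\,q_p'(T)-\Pi u_f\big)=p+o(1).
\]
For $\kappa$ small and then $n$ large, the two inequalities of Theorem \ref{main} hold for all $p$, and $|F(p)-p|<\kappa$. These properties persist when $a_p$ is cut off and mollified into an element of $C_c^\infty(0,T)$, continuously in $p$. By Brouwer's theorem, $p\mapsto p-F(p)$ has a fixed point in $P$. At that point $F(p)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reset} from Theorems \ref{thmA} and \ref{thmB}]
For each solid which is a disk, with geometric center $c_i$, put $\zeta_i=(x-c_i)^\perp\mathbf 1_{\cS_i}$. Let $\cZ(q)\subset\cH(q)$ be the span of these fields.

\medskip\noindent\emph{Step 1: the case $u^1-u\perp\cZ(q)$.}
Let $\psi\in\cH(q)$ be orthogonal to $f$ and to $\mathbb P\div\Sigma$ for all symmetric $\Sigma\in C_c^\infty(\cF(q))$. Then $\psi$ is rigid in $\cF(q)$. Since $\int f=0$ and $\int f\cdot x^\perp>0$, it is constant there. This constant is zero, by integrability or by tangency to $\partial\Omega$. So in each solid $\psi$ is a rigid field tangent to the boundary, which means that $\psi\in\cZ(q)$. Hence $f$ and the fields $\mathbb P\div\Sigma$ span a dense subspace of $\cZ(q)^\perp$.

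Let $X_p=X_{q^*,q_p}$. By a partition of unity in $p$, we can approximate $u^1_p-u_p$ uniformly by
\[
\sum_{i=0}^I\mathbb Pg_i,\qquad g_0=\lambda_0(p)f,\qquad g_i=\lambda_i(p)\div(\Sigma_i\circ X_p^{-1})\quad(i\geq1),
\]
with $\lambda_i$ continuous and $\Sigma_i\in C_c^\infty(\cF(q^*))$ symmetric. Take a path-connected compact set $\mathcal C\subset\cF(q^*)$ containing $c_*$ and the supports of the $\Sigma_i$. Choose $r<1/30$ such that $X_p(\mathcal C)$ is at distance more than $2C_1r$ from $\partial\cF(q_p)$. After splitting the $\Sigma_i$, we may assume that $g_i\in\cB(B(X_p(y_i),r))$ with $y_i\in\mathcal C$.

Apply the forces $\tau^{-1}g_i$ one after the other, each during a time $\tau$. By Lemma \ref{fast}, this achieves the desired change as $\tau\to0$. It remains to approximate the $i$-th piece, $i\geq1$, by forces $a_pf$. Join $c_*$ to $y_i$ by a finite chain of points of $\mathcal C$ whose consecutive images under each $X_p$ are less than $c_1r$ apart. Theorem \ref{thmB} moves the disk of radius $r$ supporting the force back along this chain, one link at a time, until it is centered at $X_p(c_*)=c_*$. Theorem \ref{thmA} then applies.

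\medskip\noindent\emph{Step 2: reduction of the general case.}
Let $M_i=(u,\zeta_i)_q$ and $\lambda_i=(u^1-u,\zeta_i)_q$. We will find $w\in\cV(q)\cap\cZ(q)^\perp$, continuous in $p$, with the following property as $\Lambda\to\infty$. During some time $o(1)$, the unforced solution issued from $(q,u+\Lambda w)$ moves the solids by $o(1)$ and increases each $M_i$ by $\lambda_i+o(1)$.

This is enough. We use Step 1 to add $\Lambda w$, and wait. The $\cZ$-component of the velocity is then correct up to $o(1)$. A second use of Step 1 corrects the $\cZ^\perp$-component, whatever its size.

\medskip\noindent\emph{Step 3: the case $\mu>0$.}
For a disk of radius $R_i$, take $w_i=\gamma_i(|x-c_i|)(x-c_i)^\perp$ in the fluid and $w_i=0$ in the solids. We choose $\gamma_i$ smooth and supported in a thin collar, with
\[
2\pi R_i^3\gamma_i'(R_i)=1,\qquad\gamma_i(R_i)=\gamma_i'(R_i)/(2\mu).
\]
Then $w_i$ satisfies the boundary conditions for a solid at rest. Its viscous stress exerts no force and a unit torque on the disk. Moreover $w_i\cdot\nabla w_i$ is the gradient of a radial function, which exerts neither force nor torque.

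Let $w=\sum\lambda_iw_i$, and let it move with the centers $c_i(t)$. The field $v=u-\Lambda w$ solves \eqref{sys} with an additional torque $\Lambda\lambda_i$ on the $i$-th disk and with the force
\[
\Lambda\sum_i\lambda_i\big(\Delta w_i-(v-c_i')\cdot\nabla w_i-w_i\cdot\nabla v\big).
\]
By the energy equality, $v$ is bounded in $L^\infty L^2\cap L^2H^1$ on $[0,1/\Lambda]$. Test its equation with $\zeta_i^\delta=\chi_\delta(|x-c_i|)(x-c_i)^\perp$, where $\chi_\delta$ is a cutoff equal to $1$ on the disk and to $0$ at distance $\geq\delta$ from it. The two transport terms contribute nothing, because $v$ and $c_i'$ have zero flux through circles centered at $c_i$. Hence
\[
\frac d{dt}(v,\zeta_i^\delta)_q=\Lambda\lambda_i\big(1+O(\delta)\big)+O_\delta\big(1+\|\nabla v\|_{L^2(\cF)}\big).
\]
Since $(v,\zeta_i^\delta)_q=M_i+O(\delta^{1/2})$, the increase of $M_i$ on $[0,1/\Lambda]$ is $\lambda_i+o(1)$.

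\medskip\noindent\emph{Step 4: the case $\mu=0$.}
Now the fluid exerts no torque about $c_i$, so
\[
M_i=\mathcal J_ir_i+m_i\,l_i\cdot(h_i-c_i)^\perp,\qquad M_i'=-m_ir_i\,l_i\cdot(h_i-c_i).
\]
By \eqref{hyp}, $h_i\neq c_i$. We may thus choose $w\in\cV(q)$ whose solid velocities satisfy, for every disk,
\[
r_i=1,\qquad m_i\,l_i\cdot(h_i-c_i)^\perp=-\mathcal J_i,\qquad m_i\,l_i\cdot(h_i-c_i)=-\lambda_i .
\]
Then $w\perp\cZ(q)$. On $[0,\Lambda^{-2}]$ the field $y=u/\Lambda$ is bounded in $L^\infty L^2\cap L^2H^1$, and the solids move by $O(1/\Lambda)$. If $\psi\in\cV$ is smooth in $\overline\cF$ with bounded support, then $|\mathsf b_q(y,y,\psi)|\leq C_\psi|y|^2$. By \eqref{chart}, $\mathsf m_q(y,\psi)$ therefore varies by $O_\psi(1/\Lambda)$. Such $\psi$ are dense in $\cH$, so $y\rightharpoonup w$ uniformly in time. Hence $\Pi u=\Lambda(\Pi w+o(1))$ and $M_i'=\Lambda^2(\lambda_i+o(1))$, as required.
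\end{proof}

\section{The three vortices}\label{three}

In this section we prove Theorem \ref{thmA}. We first give two ways of producing elements of $\hE$, valid for any $\cE$ and $B$. Note that $\div(\phi_{c,r}\otimes\phi_{c,r})$ is the gradient of a function supported in $\overline B(c,r)$. Consequently, any linear combination of vortices with disjoint supports is a steady Euler flow.

\subsection{Forces created by two overlapping vortices}

\begin{lemma}\label{rey}
Let $R\geq10r$, and suppose that $\phi_{x,r}-\phi_{y,r}\in\hE$ for all $x,y\in B(c,R)$. Then $\cB(B(c,R-r))\subset\hE$.
\end{lemma}

\begin{proof}
Write $\phi_x=\phi_{x,r}$. We first show that $\hE$ contains
\[
g_{x,y}=\div(\phi_x\otimes\phi_y+\phi_y\otimes\phi_x),\qquad x,y\in B(c,R).
\]
Choose $z\in B(c,R)$ at distance more than $2r$ from $x$ and $y$. Consider a family $u$ with force $\alpha_p(t)g_{x,y}$, where we may assume $\alpha_p$ smooth in $t$. Put
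\[
y_n=\sin(\pi nt/T)\big(\phi_x-\phi_z-2\alpha_p(t)(\phi_y-\phi_z)\big).
\]
The force $\tilde\xi=\partial_ty_n$ takes values in $\hE$. Up to a gradient, it differs from the force of $u+y_n$ by
\[
h_n=\big(2\sin^2(\pi nt/T)-1\big)\alpha_p\,g_{x,y}+\Delta y_n-y_n\cdot\nabla u-u\cdot\nabla y_n,
\]
which tends weakly to zero. Since $y_n(0)=y_n(T)=0$, identity \eqref{sub} and Lemmas \ref{stab}(ii) and \ref{sat}(i) give $g_{x,y}\in\hE$.

Now let $\psi\in L^2$ be orthogonal to all the $g_{x,y}$. We must show that $D(\psi)=0$ in $B(c,R-r)$. The conditions are invariant under small translations, so we may assume $\psi$ smooth by mollification. Fix $x_0\in B(c,R-r)$ and a unit vector $\nu$, and take $x,y=x_0\pm(r-\delta)\nu$. As $\delta\to0$, the tensor $\phi_x\otimes\phi_y$ is supported in a lens shrinking to $x_0$. Inside the lens it is a positive function times $-\nu^\perp\otimes\nu^\perp+o(1)$. Dividing the orthogonality relation by the integral of this function, we get $D(\psi)(x_0)\nu^\perp\cdot\nu^\perp=0$. As $\nu$ is arbitrary, $D(\psi)(x_0)=0$.
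\end{proof}

\subsection{An impulsive control strategy along an Euler flow}

\begin{lemma}\label{loop}
Let $W(s)$, $0\leq s\leq S$, be a smooth solution of the incompressible Euler equations. Let $\eta(s)$ be a smooth solution of these equations linearized at $W$. Assume that both are compactly supported in $B$. If $W(0)$, $W(S)$ and $\eta(s_0)$ belong to $\hE$ for some $s_0\in[0,S]$, then $\eta(0)\in\hE$.
\end{lemma}

\begin{proof}
We check the hypothesis of Lemma \ref{sat}(iii). Starting from $(q,u_0)$, use no force and make the four jumps
\[
\tau^{-1}W(0),\qquad\lambda_p\eta(s_0),\qquad-2\tau^{-1}W(S),\qquad\tau^{-1}W(0)
\]
at the times $0$, $\tau s_0$, $\tau S$ and $2\tau S$. Lemma \ref{sat}(ii) allows these jumps.

For $S<s\leq2S$ put $W(s)=-W(2S-s)$, which is again an Euler flow. The Euler pressures are constant outside $B$. Between the jumps, $v=u-\tau^{-1}W(t/\tau)$ therefore satisfies the assumptions of Lemma \ref{fast} with $g=\Delta W$. Its only jump is $\lambda_p\eta(s_0)$. Its initial value is $u_0$, and its final value is the velocity after the last jump.

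Let $v^*$ be the limit of $v(\tau s)$, and let $v^0$ be the solution of \eqref{lin} on $[0,S]$ with $v^0(0)=u_0$. Then $v^*(S)=v^0(S)+\lambda_p\eta(S)$. Since both $W$ and $g$ change sign in the second half, $s\mapsto v^*(2S-s)$ also solves \eqref{lin} on $[0,S]$. By backward uniqueness it equals $v^0+\lambda_p\eta$. Hence $v^*(2S)=u_0+\lambda_p\eta(0)$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Take $\cE=\R f$ and $B=U$, and identify $\R^2$ with $\mathbb C$. Write
\[
f=\phi_{0,4}+G,\qquad G=\phi_{1,\,1/10}+\phi_{i,\,1/1000}.
\]
Let $F^\sigma$ denote a field $F$ rotated about $0$ by the angle $\sigma$, and put $\dot G^\sigma=\partial_\sigma G^\sigma$.

On $B_2$, the field $\phi_{0,4}$ is a rigid rotation and has constant vorticity. So if $F$ is a steady Euler flow supported in $B_2$, the vorticity equation shows that
\begin{equation}\label{exact}
\alpha\,\phi_{0,4}+F^{\alpha s+\sigma}\quad\text{is an Euler flow, for all }\alpha,\sigma\in\R .
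\end{equation}
The same holds in the core of any other vortex.

\medskip\noindent\emph{Step 1: using the largest vortex.}
The Euler flow $W(s)=\phi_{0,4}+G^s$ satisfies $W(0)=W(2\pi)=f$. Differentiate the Euler flows $(1+\delta)(\phi_{0,4}+G^{s+\delta(s-2\pi)})$ at $\delta=0$. This gives the linearized solution
\[
\eta(s)=\phi_{0,4}+G^s+(s-2\pi)\dot G^s,\qquad\eta(2\pi)=f .
\]
By Lemma \ref{loop}, $f-2\pi\dot G^0\in\hE$, and so $\dot G^0\in\hE$.

Let $\mathcal A$ be the set of angles at distance more than $1/4$ from $0$ and $\pm\pi/2$, modulo $2\pi$. For $s_0\in\mathcal A\cap(0,2\pi)$, the fields $G$ and $G^{-s_0}$ have disjoint supports. By \eqref{exact},
\[
(1+\delta)\phi_{0,4}+(G+\delta G^{-s_0})^{s+\delta(s-s_0)}
\]
is an Euler flow. Its derivative at $\delta=0$ is
\[
\eta(s)=\phi_{0,4}+G^{s-s_0}+(s-s_0)\dot G^s,\qquad\eta(s_0)=f .
\]
Lemma \ref{loop} gives $\phi_{0,4}+G^{-s_0}-s_0\dot G^0\in\hE$. Taking differences, we find
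\begin{equation}\label{diff}
G^\sigma-G^\pi\in\hE\qquad\text{for all }\sigma\in\mathcal A .
\end{equation}

\medskip\noindent\emph{Step 2: using the middle vortex.}
Write $\phi_y=\phi_{y,1/1000}$, and recall that $c_*=e^{3\pi i/4}$. Take two points $c=e^{i\sigma}$ and $y=ie^{i\sigma'}$ of the unit circle, with $|c-c_*|<1/25$ and $|y-c|<1/25$. Then $\sigma$ and $\sigma'$ are within $1/10$ of $3\pi/4$ and $\pi/4$ respectively. By \eqref{diff}, $\hE$ contains
\[
K=G^\sigma-G^\pi\qquad\text{and}\qquad K'=G^{\sigma'}-G^\pi .
\]
The four vortices of $K$ are disjoint, so $K$ is steady. The small vortex $\phi_y$ of $G^{\sigma'}$ lies in the rigid core of the vortex $\phi_{c,1/10}$ of $K$. The other vortex of $G^{\sigma'}$ does not meet the support of $K$. With $y(s)=c+e^{i(s-S)}(y-c)$, it follows that $K+\delta\eta(s)$ is an Euler flow for every $\delta$, where
\[
\eta(s)=K'-\phi_y+\phi_{y(s)} .
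\]
Apply Lemma \ref{loop} with $W\equiv K$ and any $s_0=S>0$. We obtain $\phi_x-\phi_y\in\hE$ whenever $|x-c|=|y-c|$.

Call $x$ and $y$ equivalent if $\phi_x-\phi_y\in\hE$. Taking $c=c_*$, we see that each point of $B(c_*,\frac1{25})$ is equivalent to a point of the unit circle in that disk. Any two such points of the circle are equivalent, as we see by taking for $c$ the midpoint of their arc. So all points of $B(c_*,\frac1{25})$ are equivalent. Lemmas \ref{rey} and \ref{sat}(i) complete the proof.\qed

\section{Enlarging the control zone}\label{enl}

In this section we prove Theorem \ref{thmB}. We carry fluid into the control disk, change its vorticity there, and carry it back. Put $\rho=\exp(10)$, $\rho_1=\rho+1$ and $B=B_{4\rho_1}$. Throughout, $\tau=\exp(-k)$ with $k\to\infty$ an integer. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{flow}
For each $\beta\in(0,\frac12)$ there is $d\in(0,\frac1{20})$ with the following property. Let $O=B_{1+3d}$ and $|b|\leq d$. For large $k$ there is a smooth divergence-free field $W$ on $[0,\tau]\times\R^2$, supported in $\{1\leq|x|\leq\rho_1\}$, with $\int W\cdot x^\perp=0$, such that for each $m$:
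\begin{itemize}
\item[(i)] $W$ vanishes at $t=0$, at $t=\tau$ and on $[\frac\tau3,\frac{2\tau}3]$, and $\|W(t)\|_{C^m}\leq C_m\tau^{-1-\beta}$;
\item[(ii)] $\curl W=\omega^{\rm in}+\omega^{\rm out}$, where $\omega^{\rm in}$ is supported in $\overline B_{1+2d}$ and $\|\omega^{\rm out}\|_{C^m}+\|\partial_t\omega^{\rm out}\|_{C^m}\leq C_m\tau$;
\item[(iii)] the flow $\Phi_t$ of $W$ satisfies $\|\Phi_t^{\pm1}-{\rm id}\|_{C^m}\leq C_m$ and $\Phi_\tau={\rm id}$, and $\Phi_{\tau/2}$ converges uniformly to a diffeomorphism mapping $O+b$ onto $O$.
\end{itemize}
\end{lemma}

We shall fix an absolute value of $\beta$, take $\cE=\cB(O)$, and prove that
\begin{equation}\label{goal}
K\in\hE\quad\text{for every divergence-free }K\in C_c^\infty(O+b)\text{ with }\int K\cdot x^\perp=0 .
\end{equation}
This implies Theorem \ref{thmB}. Indeed, \eqref{goal} applies to differences of two small vortices of the same radius in $O+b$. By Lemma \ref{rey} and closedness, $\cB(O+b)\subset\hE$ for all $|b|\leq d$. Splitting symmetric tensors by a partition of unity, we get $\cB(B_{1+4d})\subset\hE$. Other radii follow by scaling.

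To prove \eqref{goal} we use Lemma \ref{sat}(iii). Let $(q,u)$ be an unforced family on $[-t_0,t_0]$, and let $\omega=\curl u$. By interior regularity \cite{S}, all space derivatives of $u$ and of $\partial_t\omega$ are bounded on $[0,t_0/2]\times\overline B$, uniformly in $p$. By interpolation they are continuous in $p$.

\subsection{The approximate solution}

We first need a way to lift vorticities to velocities supported in $B$. Fix a radial function $\varphi\geq0$ in $C_c^\infty(B_{1/2})$ with $\int\varphi=1$. Fix also $\chi_0\in C_c^\infty(B)$ equal to $1$ on $B_{3\rho_1}$. Let $\zeta$ be smooth, of mean zero and supported in $\overline B_{\rho_1}$. With $z=x_1+ix_2$ and $\mathfrak m_j=\int\zeta z^j$, set
\[
\zeta^c=\varphi\sum_{j=1}^l\frac{2\operatorname{Re}(\mathfrak m_j\bar z^j)}{\int|z|^{2j}\varphi},\qquad
\psi=\frac1{2\pi}\log|\cdot|*(\zeta-\zeta^c),\qquad
L\zeta=\nabla^\perp\Big(\chi_0\psi-\varphi\int\chi_0\psi\Big).
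\]
For $|z|>\rho_1$ we have $\psi=-\frac1{2\pi}\operatorname{Re}\sum_{j>l}\mathfrak m_j/(jz^j)$. It follows that $L\zeta$ is balanced, divergence-free and compactly supported in $B$, and that
\begin{equation}\label{lift}
\curl L\zeta=\zeta+\zeta^{\rm in}+\zeta^{\rm out},\qquad
\|\zeta^{\rm out}\|_{C^m}\leq C_m\exp(-l)\|\zeta\|_{L^1},\qquad
\|L\zeta\|_{C^m}\leq C_mC_0^l\|\zeta\|_{C^m}.
\end{equation}
Here $\zeta^{\rm in}$ is supported in $B_{1/2}$, $\zeta^{\rm out}$ is supported in $B\setminus B_{3\rho_1}$, and both are linear in $\zeta$. The constant $C_0\geq3$ is absolute. Also $L\curl K=K$, because the stream function of $K$ has compact support and zero integral.

We now fix $\beta=1/(40\log C_0)$ and take $l=\lceil4\beta k\rceil$. Then $\exp(-l)\leq\tau^{4\beta}$ and $C_0^l\leq C\tau^{-1/10}$.

Let $\gamma$ be smooth, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Define
\[
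\zeta=\big(\omega+\lambda_p\gamma(t/\tau)\curl K\big)\circ\Phi_t^{-1}-\omega,\qquad y=L\zeta,\qquad\bar u=u+W+y .
\]
Then $\bar u(0)=u(0)$ and $\bar u(\tau)=u(\tau)+\lambda_pK$. In every $C^m$ we have $\zeta=O(1)$, $\partial_t\zeta=O(\tau^{-1-\beta})$ and $y=O(\tau^{-1/10})$. The pair $(q,\bar u)$ solves \eqref{sys} with the force
\[
\bar\xi=(\partial_t-\Delta)(W+y)+\div(\bar u\otimes\bar u-u\otimes u),
\]
which is balanced and supported in $B$.

We estimate $\curl\bar\xi=(\partial_t+\bar u\cdot\nabla-\Delta)\curl\bar u$. By construction,
\[
(\partial_t+W\cdot\nabla)(\omega+\zeta)=\big(\partial_t\omega+\lambda_p\tau^{-1}\gamma'\curl K\big)\circ\Phi_t^{-1}.
\]
By Lemma \ref{flow}, the term containing $\gamma'$ is supported in a fixed compact subset of $O$. So are $\omega^{\rm in}$ and $\zeta^{\rm in}$. Outside this compact set, the largest remaining term is $\partial_t\zeta^{\rm out}=O(\tau^{4\beta-1-\beta})$. All the others are $O(\tau^{-1/10})$, since $W\cdot\nabla\zeta^{\rm out}=0$. Hence, for a fixed cutoff $\chi_1\in C_c^\infty(O)$,
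\[
\sigma:=(1-\chi_1)\curl\bar\xi=O(\tau^{-1+3\beta}).
\]

On a disk $O'$, the rotated Bogovskii operator gives a bounded right inverse $\curl_{O'}^{-1}$ of the curl, from $L^2$ functions of mean zero to $H_0^1(O')$. Let $Q$ be a bounded projection of $L^2(B)$ onto $\cB(B)$, obtained by subtracting a combination of three fixed fields in $C_c^\infty(B_{1/2})$. Put
\[
h=Q\curl_B^{-1}\Big(\sigma-\varphi\int\sigma\Big),\qquad g=\curl_O^{-1}\curl(\bar\xi-h).
\]
The second definition makes sense because $\curl(\bar\xi-h)$ is supported in $O$. Up to the gradient of a function supported in $\overline B$, we now have
\begin{equation}\label{split}
\bar\xi=g+h,\qquad\|h(t)\|_{H^1}\leq C\tau^{-1+3\beta}.
\end{equation}
As $\bar\xi$, $h$ and this gradient are balanced, $g(t)\in\cB(O)$.

\subsection{Estimating the remainder}

Let $(\tilde q,\tilde u)$ be the solution issued from $(q,u)(0)$ with the force
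\[
\tilde\xi=g+Q(\omega^{\rm in}e^\perp)\in\cB(O),\qquad e=\tilde u-\bar u\ \text{ in }B .
\]
It is given by Proposition \ref{cauchy}. For fixed $\tau$, it is continuous in $p$ by Lemma \ref{stab}(i) and Gronwall's lemma. Once the solution is known, $\tilde\xi$ is thus an admissible open-loop force.

We compare $v=\tilde u-W-y$ with $u$, and use the quantity $E$ of Lemma \ref{stab}. All estimates are made while $E\leq c$, and $\|\cdot\|$ is the norm of $L^2(B)$. Let $\varsigma=\curl e$. Take a cutoff $\chi\in C_c^\infty(B\setminus\overline B_{1/2})$ equal to $1$ near $\{1\leq|x|\leq\rho_1\}$, and set
\[
Z=\|\chi^2\varsigma\|^2,\qquad J=\|\nabla(\chi^2\varsigma)\| .
\]

\medskip\noindent\emph{The energy.}
The field
\[
W\cdot\nabla e+e\cdot\nabla W-\nabla(W\cdot e)=(\omega^{\rm in}+\omega^{\rm out})e^\perp+\varsigma W^\perp
\]
is balanced, hence fixed by $Q$. By \eqref{sub} and \eqref{split}, the force of $v$ is therefore
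\[
G=-h-Q(\omega^{\rm out}e^\perp+\varsigma W^\perp)-y\cdot\nabla e-e\cdot\nabla y .
\]
Consequently
\[
\Big|\int_BG\cdot e\Big|\leq C\big(\tau^{-1+3\beta}+\tau^{-1-\beta}Z^{1/2}\big)\|e\|+C\tau^{-1/10}\|e\|^2 .
\]
Since $E(0)=0$, Lemma \ref{stab}(i) gives, for small $\tau$,
\begin{equation}\label{en}
E(t)\leq C\Big(\tau^{3\beta}+\tau^{-\beta}\sup_{[0,t]}Z^{1/2}\Big).
\end{equation}

\medskip\noindent\emph{The vorticity.}
We have $\curl(\omega^{\rm in}e^\perp)=e\cdot\nabla\omega^{\rm in}$. On the support of $\chi$, subtracting the vorticity equations of $\tilde u$ and $\bar u$ therefore gives
\[
\partial_t\varsigma+(W+u+y+e)\cdot\nabla\varsigma-\Delta\varsigma=-e\cdot\nabla(\omega+\zeta+\omega^{\rm out}+\zeta^{\rm out})-\curl h .
\]
The gradient on the right is bounded. Multiply by $\chi^4\varsigma$ and integrate. The large field $W$ drops out because $W\cdot\nabla\chi=0$. With Ladyzhenskaya's inequality we obtain
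\[
\tfrac12Z'+J^2\leq C\|\chi\varsigma\|\Big(\|\chi\varsigma\|+\tau^{-1/10}Z^{1/2}+\|e\|_{L^4(B)}Z^{1/4}J^{1/2}\Big)+C\big(\|e\|+\tau^{-1+3\beta}\big)Z^{1/2}.
\]
Moreover $\|\chi\varsigma\|^2=\int\chi^2\varsigma\,\curl e\leq J\|e\|$. Young's inequality now yields
\[
Z'\leq C\|e\|^2+C\big(\tau^{-1/5}+\|e\|^4_{L^4(B)}\big)Z+C\tau^{-1+3\beta}Z^{1/2}.
\]
Here $Z(0)=0$ and $\int_0^t\|e\|_{L^4(B)}^4\leq CE(t)^4\leq C$. By Gronwall's lemma,
\begin{equation}\label{ens}
\sup_{[0,t]}Z^{1/2}\leq C\big(\tau^{1/2}E(t)+\tau^{3\beta}\big).
\end{equation}

Since $\beta<\frac12$, \eqref{en} and \eqref{ens} give $E(t)\leq C\tau^{2\beta}$. For small $\tau$ the threshold $c$ is never reached, and the solution exists on $[0,\tau]$. Finally $\tilde u(\tau)=v(\tau)+\lambda_pK$ tends to $u(0)+\lambda_pK$, and the displacements tend to zero, uniformly in $p$. This proves \eqref{goal} and Theorem \ref{thmB}.\qed

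\section{Conclusion}\label{end}

Sections \ref{three} and \ref{enl} supply the two results assumed in Section \ref{prel}, so Theorem \ref{main} is proved. We note two consequences. By applying the theorem on consecutive intervals, one can prescribe the positions and velocities of all the solids exactly at any finite set of positive times. By rescaling time, one sees that the same profile \eqref{prof} works for every positive viscosity. The profile thus depends on nothing but the control disk.

\appendix
\section{Design of the controls: proof of Lemma \ref{flow}}\label{app}

Write $X\wedge Y=X_1Y_2-X_2Y_1$. For divergence-free fields,
\[
[X,Y]:=X\cdot\nabla Y-Y\cdot\nabla X=\nabla^\perp(X\wedge Y).
\]

\paragraph{The drift.}
Choose $\kappa\in C^\infty([0,1];[0,1])$ such that $\kappa(|x|^{-2})$ is supported in $\{1+d<|x|<1+5d\}$ and equals $1$ on $\{1+2d\leq|x|\leq1+4d\}$. Put
\[
\Psi=\kappa(|x|^{-2})\,b\wedge x,\qquad\Theta=\nabla^\perp\Psi,
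\]
extended by zero to $B_1$. On the smaller annulus, $\Theta=-b$. The time-one flow of $\Theta$ therefore translates $\partial(O+b)$ to $\partial O$, and so maps $O+b$ onto $O$.

\paragraph{Approximation by brackets.}
The Bernstein polynomials
\[
\sum_{i=0}^k\kappa(i/k)\binom kis^i(1-s)^{k-i}=\sum_jc_js^j
\]
converge to $\kappa$ in every $C^m([0,1])$; see \cite{Lo}. Since $\kappa$ vanishes on $[0,1-10d]$, only powers $k/2\leq j\leq k$ occur. Furthermore
\[
\sum_j|c_j|\leq\sum_{i\leq10dk}\binom ki2^i\leq\Big(\frac{\mathrm e}{5d}\Big)^{10dk}\leq\exp(\beta k/40),
\]
provided $d$ is small enough in terms of $\beta$. This fixes $d$.

In complex notation, the fields $b\bar z^{-(j-1)}$ and $\bar z^{-j}$ are divergence-free and irrotational away from $0$. Their wedge product is $|x|^{-2j}\,b\wedge x$. Multiply their homogeneous stream functions by a radial cutoff supported in $\{1\leq|x|\leq\rho_1\}$ and equal to $1$ on $\{1+d\leq|x|\leq\rho\}$. Call the resulting fields $X_j$ and $Y_j$. Their $C^m$ norms are $O(k^m)$, and $O(k^m\rho^{-k/2})$ on $\{|x|\geq\rho\}$. Hence
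\[
\Psi_k:=\sum_jc_jX_j\wedge Y_j\longrightarrow\Psi\quad\text{in }C^m(\{|x|\geq1+d\}).
\]
Take a radial cutoff $\chi_2\in C_c^\infty(B_{1+2d})$ equal to $1$ on $B_{1+d}$, and put $X_0=\nabla^\perp(\chi_2(\Psi-\Psi_k))$. Then
\[
\Theta_k:=X_0+\sum_j[X_j,c_jY_j]\longrightarrow\Theta\quad\text{in every }C^m(\R^2).
\]

The stream functions of $X_j$ and $Y_j$ have zero angular mean, and that of $X_0$ is odd. So all these fields have zero moment against $x^\perp$. Their curls are supported in $\overline B_{1+2d}\cup\{|x|\geq\rho\}$. For fixed $m$ and large $k$, the sum of the $C^m$ norms of $X_0$, the $X_j$ and the $c_jY_j$ is at most $M=\exp(\beta k/20)$. On $\{|x|\geq\rho\}$ this sum is at most $\tau^4$.

\paragraph{Realization of the brackets.}
Let $n=\lceil M^8\rceil$ and $\delta=n^{-1/2}$. For each $j$ in turn, follow the time-one flows of
\[
\delta X_j,\qquad\delta c_jY_j,\qquad-\delta X_j,\qquad-\delta c_jY_j .
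\]
Then follow the time-one flow of $\delta^2X_0$. Call $\mathcal T$ the resulting map. All partial compositions in this cycle are ${\rm id}+O(\delta M)$ in $C^m$. Taylor expansion to second order gives
\[
\mathcal T={\rm id}+\delta^2\Theta_k+O_{C^m}(\delta^3M^3)={\rm id}+\frac1n\big(\Theta+o_{C^m}(1)\big),
\]
because $\delta M^3\leq1/M$. By the chain rule and the discrete Gronwall lemma, the maps $\mathcal T^i-{\rm id}$, $i\leq n$, are bounded in $C^m$, and $\mathcal T^n$ converges uniformly to the time-one flow of $\Theta$. The inverse maps obey similar bounds, since all these maps preserve area.

The $n$ cycles consist of at most $5kn\leq\tau^{-\beta}$ elementary flows. Run them on equal subintervals of $[0,\tau/3]$, each with a fixed smooth time profile of integral one, rescaled and compactly supported in its subinterval. Put $W=0$ on $[\tau/3,2\tau/3]$, and $W(t)=-W(\tau-t)$ on $[2\tau/3,\tau]$. Then (iii) holds. For $i=0,1$,
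\[
\|\partial_t^iW\|_{C^m}\leq C_m\tau^{-(1+\beta)(1+i)},
\]
with an additional factor $\tau^4$ on $\{|x|\geq\rho\}$. This gives (i) and (ii), with $\omega^{\rm out}$ the part of $\curl W$ supported in $\{|x|\geq\rho\}$.\qed

\end{document}
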